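\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbP}{\mathbb P}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbR}{\mathbb R}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbE}{\mathbb E}
\newcommand{\mbV}{\mathbb V}
\newcommand{\cM}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\onu}{\overline\nu}
\newcommand{\txi}{\widetilde\xi}
\newcommand{\tB}{\widetilde B}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
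\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Complete families of curves of compact type]{Complete Subvarieties of the Moduli Space of Curves of Compact Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we determine the largest dimension of a complete subvariety of the moduli space of complex curves of compact type: it is $\lfloor 3g/2\rfloor-2$ in every genus $g\ge 2$. This value was known for $g\le 23$, whereas for large $g$ the best upper bound was $2g-4$. The main step is to show that a complete irreducible subvariety containing a smooth curve has dimension at most $g-1$. The same bound follows for all complete subvarieties of the closed Torelli locus. We compare two estimates for the loci along which a space of holomorphic differentials keeps its periods. The first comes from pushing forward the first variation of the Abel--Jacobi map. The second comes from the vanishing of the class $\lambda_g$ and from an analysis of the monodromy group.
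\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A stable curve is of {\it compact type} if its Jacobian is an abelian variety. The moduli space~$\cM^\ct_{g,n}$ of such curves carries all the geometry of the double ramification hierarchy. Indeed, the class~$\lambda_g$, which enters every Hamiltonian, vanishes on the complement of $\cM^\ct_{g,n}$, and on $\cM^\ct_{g,n}$ Hain's formula \cite{Hai13,MW13} expresses the double ramification cycle through the Abel--Jacobi map. Buryak, Dubrovin, Gu\'er\'e and Rossi differentiated this expression and found that its first variation has zero push-forward along the curve \cite[Lemma 5.1]{BDGR18}. A count of marked points then gave them the vanishing theorem on which their description of the partition function rests.\\

Integration against $\lambda_g$ resembles integration over a complete subvariety of $\cM_g^\ct$ of dimension $2g-3$ (see \cite{CLS26,CDF26} for recent work on the resulting pairings). In positive characteristic such a subvariety exists, namely the locus of curves of $p$-rank zero \cite{FvdG04}. Over the complex numbers it is an old problem to find how large a complete subvariety of $\cM_g^\ct$ can be. Diaz obtained the bound $2g-3$ from his bound $g-2$ for $\cM_g$ \cite{Dia84,Dia87}. Keel and Sadun, in their proof of Oort's conjecture, lowered it to $2g-4$ for $g\ge 3$ \cite{KS03}. The bound $3g/2-2$ was announced by Krichever \cite{Kri12}, who used the real normalized differentials of Whitham theory. To our knowledge, that argument was never completed.\\

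The closest earlier work is by Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST24}, who solved the corresponding problem for the moduli space $\cA_g$ of principally polarized abelian varieties. A complete subvariety through a very general point of $\cA_g$ has dimension at most $g-1$, but there are compact Shimura subvarieties of dimension about $g^2/16$. They deduced that the answer for $\cM_g^\ct$ is $\lfloor 3g/2\rfloor-2$ when $2\le g\le 23$, and that complete subvarieties of the closed Torelli locus have dimension at most $g-1$ when $g\le 15$. The quadratic growth of the Shimura subvarieties is the reason for these restrictions on the genus.\\

In this paper we remove both restrictions. We prove that {\it for every $g\ge 2$ the largest dimension of a complete subvariety of $\cM_g^\ct$ is $\lfloor 3g/2\rfloor-2$} (Theorem~\ref{theorem:main}). This follows from a stronger statement: {\it a complete irreducible subvariety of $\cM_g^\ct$ that meets $\cM_g$ has dimension at most~$g-1$}. If the subvariety is not a point and its Jacobians have a fixed part of dimension $f$, the bound becomes $g-f-1$ (Theorem~\ref{theorem:interior}). As a consequence, the bound $g-1$ holds for the closed Torelli locus in every genus (Corollary~\ref{corollary:Torelli}).\\

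Part of our argument resembles the method of \cite{BDGR18} recalled above: we work on compact type with $\lambda_g$ and the Abel--Jacobi map, take a first variation, push it forward and count points. We deal with loci instead of cohomology classes. The hierarchy itself is not used, and our push-forward statement, Lemma~\ref{lemma:push-forward}, is an analogue of theirs and not a consequence of it. The loci in question are the {\it isoperiodic loci}, along which a $u$-dimensional space of holomorphic differentials keeps its periods. In Section~\ref{section:families} we show that, for $u\ge 2$, such a locus has at most $g-u$ moduli, unless the differentials come from a curve of smaller genus. In Section~\ref{section:small codimension} we show that every non-constant complete family contains an isoperiodic locus of codimension less than $u$, for some $u\ge 2$. An induction in Section~\ref{section:main} adds up the two estimates. In this way the large compact Shimura varieties stop being an obstacle: whatever makes them compact also produces isoperiodic loci of very small codimension.\\

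Several ingredients come from elsewhere. The pointwise use of the vanishing of $\lambda_g$ is due to Keel and Sadun \cite{KS03}. The combination of the Ax--Schanuel theorem with rational translates of a product subdomain, and the recourse to Satake's classification, come from \cite{GMST24}. Foliations defined by fixing periods were applied to complete subvarieties in \cite{GK09,Kri12}. Section~\ref{section:families} is in the tradition of the Castelnuovo--de Franchis theorem and of \cite{AC81,Pir89,PT20}, and it uses an exact sequence from \cite{GL85}.


\section{Complete families and isoperiodic loci}

In this section we fix the terminology and explain what the vanishing of $\lambda_g$ says about periods. We work over $\mbC$. A point is {\it very general} if it lies outside a suitable countable union of proper closed subvarieties.

\subsection{Complete families of curves}

Let $g\ge 2$. By a {\it complete family} we mean a family $\pi\colon\cC\to B$ of stable curves of genus $g$ and of compact type, such that $B$ is a smooth connected projective variety, the general fiber is smooth, and the map $B\to\cM_g^\ct$ is generically finite onto its image. Every complete irreducible subvariety of $\cM_g^\ct$ that meets $\cM_g$ is the image of a complete family. To see this, lift it to a projective scheme that is finite over the stack $\oM_g$, and resolve the singularities.

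The Jacobians of a complete family form an abelian scheme over the whole of $B$. We will also use the fact that the Torelli map $\cM_g^\ct\to\cA_g$ is proper.

\subsection{Variations of Hodge structure}\label{subsection:variations}

By a {\it variation} on a smooth connected variety $B$ we mean a polarized variation $\mbV$ of rational Hodge structure of type $(1,0)+(0,1)$ that admits an integral lattice. In other words, $\mbV$ is the first cohomology of a polarized abelian scheme. We denote its rank by $2g$ and its Hodge bundle by $\mbE$. On the universal cover $\tB$, or on a small ball in $B$, we identify all the fibers of $\mbV$ with one rational vector space $V$. Then $\mbE_b$ is a $g$-dimensional subspace of $V_\mbC$ that depends holomorphically on $b$.

For $b\in B$ and a subspace $U\subset\mbE_b$, the {\it isoperiodic locus} $\Lambda(b,U)$ is the germ at $b$ of the analytic set
$$
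\{b'\,|\,U\subset\mbE_{b'}\}.
$$
Its codimension is that of a component of the largest dimension.

Let $H\subset\Sp(V)$ be the identity component of the Zariski closure of the monodromy group, and let $G$ be the Mumford--Tate group at a very general point. We need the following standard facts (see \cite[Section 4]{Del71}, \cite[Theorem 1]{And92} and \cite[Section 3]{Moo98}).
\begin{enumerate}
\item The group $H$ is semisimple and is a normal subgroup of $G^\der$. The Mumford--Tate group at any point of $\tB$ is contained in $G$.
\item There is a decomposition of variations $\mbV=\mbV^H\oplus\mbV'$. The Hodge bundle of the {\it fixed part} $\mbV^H$ is locally constant.
\item The period map $\varphi$ sends $\tB$ to a single orbit $D$ of the identity component $H(\mbR)^+$. This orbit is a hermitian symmetric domain.
\end{enumerate}
Note that $V^H$ is the largest subspace on which the monodromy acts through a finite group. For a complete family we take $\mbV=R^1\pi_*\mbQ$ and put $f:=\frac12\dim V^H$.

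\subsection{Hain's formula and the class $\lambda_g$}

On a polarized abelian scheme of relative dimension $g\ge 1$, the rational class of the zero section is a multiple of $\theta^g$, where $\theta$ is the symmetric class of the polarization, trivialized along the zero section \cite{DM91}. The pull-back of this identity by the Abel--Jacobi section $\cO(\sum a_ip_i)$ is Hain's formula for $\DR_g(a_1,\ldots,a_n)$. Its pull-back by the zero section, which corresponds to $a_1=\ldots=a_n=0$, gives
\begin{gather}\label{eq:lambda vanishing}
\lambda_g=c_g(\mbE)=0\in H^{2g}(B,\mbQ)
\end{gather}
(see also \cite{vdG99}). The isoperiodic locus of one differential is defined by $g$ equations. Over a complete base they are never independent.

\begin{lemma}[cf. \cite{KS03}]\label{lemma:lambda}
Consider a variation of rank $2g>0$ on a smooth connected projective variety $B$. Then $\codim\Lambda(b,\mbC\omega)\le g-1$ for all $b\in B$ and $\omega\in\mbE_b$.
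\end{lemma}
\begin{proof}
We can assume that $d:=\dim B\ge g$. In a unitary frame of $\mbE$, the differential of the period map is a symmetric matrix $(\beta_{ij})$ of $(1,0)$-forms, and the curvature of the Hodge metric is the matrix $\left(\sum_k\beta_{ik}\wedge\overline\beta_{jk}\right)$. Expanding its determinant, we see that the top Chern form of $\mbE$ is a non-zero constant multiple of
$$
\sum_{k_1,\ldots,k_g}\alpha_{k_1\ldots k_g}\wedge\overline\alpha_{k_1\ldots k_g},\quad\text{where}\quad\alpha_{k_1\ldots k_g}:=\sum_{\sigma\in S_g}\operatorname{sgn}(\sigma)\,\beta_{\sigma(1)k_1}\wedge\ldots\wedge\beta_{\sigma(g)k_g}.
$$
Multiply this form by the $(d-g)$-th power of a K\"ahler form and integrate over $B$. All the summands have the same sign, so \eqref{eq:lambda vanishing} forces every $\alpha_{k_1\ldots k_g}$ to vanish identically. Hence, for any vector $(w_1,\ldots,w_g)$,
$$
\bigwedge_{i=1}^g\left(\sum\nolimits_k\beta_{ik}w_k\right)=\frac{1}{g!}\sum_{k_1,\ldots,k_g}\alpha_{k_1\ldots k_g}w_{k_1}\cdots w_{k_g}=0.
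$$
This means that the map $T_bB\to V_\mbC/\mbE_b$, $\xi\mapsto\nabla_\xi\omega$, is not surjective for any $b$ and $\omega\in\mbE_b$. So the tautological map from the total space of $\mbE$ over a ball to $V_\mbC$ has rank at most $2g-1$ everywhere. Its fibers therefore have dimension at least $(d+g)-(2g-1)$ at every point, and these fibers are the loci $\Lambda(b,\mbC\omega)$.
\end{proof}


\section{Geometric properties of isoperiodic families of curves}\label{section:families}

In this section we bound the number of moduli of a family of smooth curves along which at least two differentials keep their periods. Completeness plays no role here.

\subsection{First variation of the Abel--Jacobi map}

Let $\cC\to S$ be a holomorphic family of smooth projective curves of genus $h$ over a small ball. Let $U\subset H^1(C_s,\mbC)$ be a constant subspace of dimension $u\ge 2$ that is contained in $H^0(C_s,K_{C_s})$ for all $s\in S$. We call this an {\it isoperiodic family}. It is {\it primitive} if there is no $s$ for which all the forms in $U$ are pulled back by a map of degree at least $2$ from $C_s$ to a smooth curve.

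Denote by $\omega$ the tautological $U^*$-valued holomorphic form on $C=C_s$, and by $L\subset K_C$ the line bundle generated by $U$. The saturation of the image of $\omega\colon T_C\to U^*\otimes\cO_C$ is $L^{-1}$. The quotient
$$
N:=(U^*\otimes\cO_C)/L^{-1}
$$
is a globally generated vector bundle of rank $u-1$ with determinant $L$. Since $\deg L>0$, the constant sections form a subspace $U^*\subset H^0(C,N)$.

Choose a section $s\mapsto p_s$ of the family and consider the Abel--Jacobi map
$$
X(p):=\int_{p_s}^p\omega\in U^*,\qquad p\in C_s.
$$
It is a multivalued holomorphic function on the total space $\cC$. Its periods do not depend on $s$, so $dX$ is a single-valued $1$-form on $\cC$. Given $\xi\in T_sS$, lift it locally along $C_s$ to a holomorphic field $\txi$ of tangent vectors to $\cC$. A change of the lift changes $dX(\txi)$ by a section of $L^{-1}$. We thus obtain linear maps
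$$
\nu\colon T_sS\to H^0(C_s,N),\quad\nu(\xi):=dX(\txi)\bmod L^{-1},\qquad\quad\onu\colon T_sS\to H^0(C_s,N)/U^*.
$$

\begin{lemma}\label{lemma:kernel}
Suppose that the family is primitive. Then, for $s$ in a dense open subset of $S$, the kernel of $\onu$ is contained in the kernel of the Kodaira--Spencer map.
\end{lemma}
\begin{proof}
The pairs $(\xi,c)\in T_sS\oplus U^*$ with $\nu(\xi)=c$ form the kernel of the morphism of holomorphic vector bundles
$$
TS\oplus(U^*\otimes\cO_S)\to\Lambda^2U^*\otimes\mbE,\qquad(\xi,c)\mapsto(dX(\txi)-c)\wedge\omega.
$$
On a dense open subset this kernel is a subbundle. Let $(\xi,c)$ be a local section of it and let $s(t)$ be an integral curve of $\xi$. On the surface formed by the curves $C_{s(t)}$, the differential of the map $X-\int_0^tc(s(t'))dt'$ has rank at most one. Near a point of $C_{s(0)}$ where $\omega\ne 0$ the rank is exactly one, and the level curves are transverse to the fibers. Moving along them, we get isomorphisms between a neighborhood of this point in $C_{s(0)}$ and open subsets of $C_{s(t)}$, which preserve $\omega$.

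Let $\omega_1,\ldots,\omega_u$ be a basis of $U$, and consider the rational functions $x_i:=\omega_i/\omega_1$ and $y:=dx_2/\omega_1\ne 0$. They generate the function field of some quotient of $C_{s(t)}$. The forms $\omega_i=x_i\,dx_2/y$ descend to this quotient. They are holomorphic there, because a pole would pull back to a pole. By primitivity, the $x_i$ and $y$ generate the whole function field. Our local isomorphisms preserve these functions, and hence the polynomial relations between them. So $C_{s(t)}\cong C_{s(0)}$ for all small $t$. The corresponding path in the Teichm\"uller space is then constant, and the Kodaira--Spencer class of $\xi$ is zero.
\end{proof}

\subsection{Push-forward property}

The linear system $U$ maps $C=C_s$ to $\mbP^{u-1}$. Let $R=R_s$ be the normalization of the image, and let $\delta\colon C\to R$ be the induced map. The bundles $L$ and~$N$ are pulled back from $\mbP^{u-1}$, so $L=\delta^*L_R$ and $N=\delta^*N_R$, where $N_R=(U^*\otimes\cO_R)/L_R^{-1}$. Write $\delta_*\cO_C=\cO_R\oplus Q$, where $Q$ is the kernel of the trace. Then $H^0(R,Q)=0$ and
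\begin{gather}\label{eq:trace decomposition}
H^0(C,N)=H^0(R,N_R)\oplus H^0(R,N_R\otimes Q).
\end{gather}
The first summand contains $U^*$. The projection onto it is the push-forward $\Tr_\delta$ divided by the degree of $\delta$.

\begin{lemma}\label{lemma:push-forward}
For $s$ in a dense open subset of $S$ the following holds. If $R_s$ is rational, then $\Tr_\delta\nu(\xi)\in U^*$ for all $\xi\in T_sS$.
\end{lemma}
\begin{proof}
Over a dense open subset of $S$ the base divisor of $U$ has constant degree, so we have a holomorphic map $\cC\to\mbP^{u-1}\times S$. Let $\cR$ be the normalization of its image. By generic smoothness, over a smaller dense open subset $\cR\to S$ is a smooth family with fibers $R_s$, and $\delta\colon\cC\to\cR$ is a finite map. Suppose that the fibers are rational.

Take $y,y'\in R_s$ outside the branch locus. The divisor $\delta^{-1}(y)-\delta^{-1}(y')$ is principal. In other words, for all $(s,y,y')$ the curve $C_s$, marked by this divisor, lies in the double ramification locus with weights $(1,\ldots,1,-1,\ldots,-1)$, where the Abel--Jacobi section vanishes. Hence any local branch of
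$$
\sum_{p\in\delta^{-1}(y)}X(p)-\sum_{p\in\delta^{-1}(y')}X(p)
$$
takes values in the group of periods of $\omega$. This group is countable and independent of $s$, so the branch is constant on $\cR\times_S\cR$. Lift $\xi$ to tangent vectors to $\cR$ at $y$ and $y'$, and lift these to vectors $\txi$ at the preimages. Differentiating, we find that the vector $\sum_{p\in\delta^{-1}(y)}dX_p(\txi)\in U^*$ does not depend on $y$. This vector represents the value of $\Tr_\delta\nu(\xi)$ at $y$.
\end{proof}

\subsection{Number of moduli}

Let us now count the sections in \eqref{eq:trace decomposition}.

\begin{lemma}\label{lemma:count}
1) We have $h^0(N_R\otimes Q)\le h-h^0(L_R)$.\\
2) If $R$ is not rational, then $h^0(N_R)\le h^0(L_R)$.
\end{lemma}
\begin{proof}
Since $N_R$ is a globally generated bundle of rank $u-1$ on a curve, $u-2$ general sections give an exact sequence $0\to\cO_R^{u-2}\to N_R\to L_R\to 0$. We tensor it with $Q$ and use that $H^0(Q)=0$:
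$$
h^0(N_R\otimes Q)\le h^0(L_R\otimes Q)=h^0(C,L)-h^0(L_R)\le h-h^0(L_R).
$$

Part 2 is clear for $u=2$, when $N_R=L_R$. Let $u\ge 3$. By the general position theorem \cite[Chapter III, \S1]{ACGH85}, a general hyperplane section of $R$ is reduced and any $u-1$ of its points are linearly independent in $\mbP^{u-1}$. Choose points $z_1,\ldots,z_{u-2}$ in it. Then the pencil of hyperplanes through them has base divisor exactly $\sum z_i$. A vector $v_i\in U^*$ representing the image of $z_i$ is a section of $N_R$ that vanishes at $z_i$. The zero divisor of $v_1\wedge\ldots\wedge v_{u-2}$ is the base divisor of the pencil. Therefore, as in \cite{GL85}, we have an exact sequence of vector bundles
$$
0\to\bigoplus_{i=1}^{u-2}\cO_R(z_i)\to N_R\to L_R\left(-\sum z_i\right)\to 0.
$$
As $R$ is not rational, $h^0(\cO_R(z_i))=1$. The points $z_i$ impose independent conditions on $U$, and hence on $H^0(L_R)$. So $h^0(N_R)\le(u-2)+h^0(L_R)-(u-2)$.
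\end{proof}

\begin{proposition}\label{proposition:moduli}
The Kodaira--Spencer map of a primitive isoperiodic family has rank at most $h-u$ at every point.
\end{proposition}
\begin{proof}
By semicontinuity, it suffices to consider a point where Lemmas~\ref{lemma:kernel} and~\ref{lemma:push-forward} apply, and to bound the rank of $\onu$ there. If $R$ is not rational, then $h^0(C,N)\le h$ by \eqref{eq:trace decomposition} and Lemma~\ref{lemma:count}, so the target of $\onu$ has dimension at most $h-u$. If $R$ is rational, then Lemma~\ref{lemma:push-forward} places the image of $\onu$ in the second summand of \eqref{eq:trace decomposition}. Its dimension is at most $h-h^0(L_R)\le h-u$.
\end{proof}

\subsection{Families of quotients}\label{subsection:quotients}

Consider an algebraic family $\cC\to B^\circ$ of smooth curves of genus $g\ge 2$ over a smooth connected variety. The non-constant maps from its fibers to smooth curves of genus at least~$2$ have degree at most $g-1$. Up to isomorphism of the target, they are therefore parameterized by an algebraic space of finite type over $B^\circ$, which has finite fibers by the theorem of de Franchis. With its reduced structure, it is finite and \'etale over a dense open subset of $B^\circ$.

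Splitting this covering, we obtain a smooth connected variety $B^*$, an \'etale map $B^*\to B^\circ$, and finitely many morphisms of families of smooth curves over $B^*$,
$$
\phi_j\colon\cC\to\cC^{(j)},\qquad j=1,\ldots,k,
$$
such that every quotient of genus at least $2$ of every fiber is given by some $\phi_j$. The identity map is one of them. Denote by $h_j$ the genus of $\cC^{(j)}$. After shrinking $B^*$, we can assume that the Kodaira--Spencer map of $\cC^{(j)}$ has constant rank $\mu_j$.

\begin{proposition}\label{proposition:quotient}
Let $b\in B^*$ and let $U\subset\mbE_b$ be a subspace of dimension $u\ge 2$. Then there exists $j$ such that
$$
h_j\ge u\qquad\text{and}\qquad\mu_j\le h_j-u+\codim\Lambda(b,U).
$$
\end{proposition}
\begin{proof}
Over a ball around $b$, the subspaces $\phi_j^*H^1(C^{(j)},\mbC)\subset V_\mbC$ are constant. Among those that contain $U$, choose one with the smallest $h_j$. Let $S$ be a small ball in the smooth locus of a component of $\Lambda(b,U)$ of the largest dimension. Since $\phi_j^*$ is an injective morphism of Hodge structures, $U$ consists of holomorphic forms on $C^{(j)}_s$ for all $s\in S$. In particular, $h_j\ge u$.

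The isoperiodic family $\cC^{(j)}|_S$ is primitive. Indeed, a proper quotient of $C^{(j)}_s$ carrying $U$ would have genus at least $2$ and less than $h_j$. It would be given by some $\phi_i$, contrary to the choice of~$j$. By Proposition~\ref{proposition:moduli}, the Kodaira--Spencer map of $\cC^{(j)}$ has rank at most $h_j-u$ on $T_sS$. It remains to note that $T_sS$ has codimension $\codim\Lambda(b,U)$ in $T_sB^*$.
\end{proof}


\section{Isoperiodic loci of small codimension}\label{section:small codimension}

This section is about abelian schemes over a complete base, and curves do not appear in it. Its goal is the following statement.

\begin{proposition}\label{proposition:small codimension}
Let $\mbV\ne 0$ be a variation on a smooth connected projective variety $B$, with $V^H=0$. Then for a very general point $b\in B$ there exists a subspace $U\subset\mbE_b$ such that
$$
\dim U\ge 2\qquad\text{and}\qquad\codim\Lambda(b,U)\le\dim U-1.
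$$
\end{proposition}

We are free to pass to a finite \'etale cover of $B$, so we assume that the monodromy group lies in a neat arithmetic subgroup $\Gamma$ of $H(\mbQ)$, contained in $H(\mbR)^+$. We are also free to replace $\mbV$ by a non-zero subvariation. Denote by $\rho$ the generic rank of the period map. It is positive, because the monodromy is infinite. If
\begin{gather}\label{eq:rank bound}
\rho\le g-1,
\end{gather}
then $U=\mbE_b$ has the required properties.

In Section~\ref{subsection:reduction} we construct $U$ directly, except in four classical cases. In Section~\ref{subsection:transversality} we derive a transversality statement for these cases. We use it in Sections~\ref{subsection:type I} and~\ref{subsection:other types} to prove \eqref{eq:rank bound} for each of them.

\subsection{Reduction to four classical cases}\label{subsection:reduction}

Let us recall Albert's classification in the form we need (see \cite{Shi63} and \cite[Section 4]{Kot92}). Let $A$ be a division algebra over $\mbQ$ with a positive involution. Denote by $K$ its center, by $m^2$ its dimension over $K$, and by $e$ the degree of the maximal totally real subfield $F\subset K$. Let $W$ be an $A$-module of dimension $r$ with a rational symplectic form for which the involution is the adjunction. The real points of the centralizer of $A$ in $\Sp(W)$ form a product of $e$ connected classical groups. This product acts transitively on the non-empty set $D(W)$ of polarized Hodge structures on $W$ that commute with $A$. The possibilities are as follows:
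$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|c|c|c|c|}
\hline
\text{type}&A&\text{factors}&\frac12\dim_\mbQ W&\dim D(W)\\
\hline
\text{I}&F&\Sp(r,\mbR)&er/2&er(r+2)/8\\
\text{II}&\text{totally indefinite quaternion}&\Sp(2r,\mbR)&2er&er(r+1)/2\\
\text{III}&\text{totally definite quaternion}&\SO^*(2r)&2er&er(r-1)/2\\
\text{IV}&\text{$K$ is a CM field}&\mathrm{U}(p_i,q_i)&em^2r&\sum_{i=1}^ep_iq_i\\
\hline
\end{array}
$$
In the last line, $p_i+q_i=mr$.

\begin{lemma}\label{lemma:reduction}
It is enough to prove Proposition~\ref{proposition:small codimension} under the following assumptions.
\begin{enumerate}
\item The algebra $A=\End_H(V)$ is a division algebra and acts by endomorphisms of the variation.
\item The group $H$ is the derived group of the centralizer of $A$ in $\Sp(V)$ (taken connected), and it is almost simple over $\mbQ$. In particular, $D=D(V)$.
\item We have $r\ge 3$ in type II and $r\ge 5$ in type III. In type IV, we have $r\ge 4$ and $p_i,q_i\ge m$ for all $i$.
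\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fh_\mbC=\bigoplus_\tau\fh_\tau$ be the decomposition of the complexified Lie algebra of $H$ into simple ideals. Fix a point of $\tB$, and let $J$ be the operator equal to $1$ on $V^{1,0}$ and to $0$ on $V^{0,1}$. Since $H$ is normal in the reductive group $G$, we can write
$$
J=\sum_\tau J_\tau+J',
$$
where $J_\tau\in\fh_\tau$, the operator $J'$ commutes with $H$, and all the summands are semisimple. We call $\tau$ {\it active} if $J_\tau\ne 0$. The domain $D$ is a product of domains $D_\tau$ over the active $\tau$. Every orbit of $\operatorname{Aut}(\mbC)$ on the set of ideals contains an active one. Otherwise some rational ideal of $\fh$ would be a polarized variation of Hodge structure of type $(0,0)$ with an integral lattice. It would then have finite monodromy, although $H$ acts on it non-trivially.

Decompose $V_\mbC$ into irreducible $H$-modules on which $J'$ is a scalar. Each summand is a non-trivial tensor product $M=\bigotimes_\tau M_\tau$, and it is compatible with the Hodge decomposition at every point of $D$. As $J$ has only two eigenvalues, at most one active $\tau$ acts non-trivially on $M$. The group $\operatorname{Aut}(\mbC)$ permutes the isomorphism classes of the summands. We proceed in five steps.

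{\it Step 1}. Suppose that no active $\tau$ acts on some $M$. Then $J$ is a scalar on $M$, so either $M$ or its complex conjugate lies in $\mbE_b$ for all $b$. We take it for $U$. Then $\dim U\ge 2$ and the codimension is zero.

{\it Step 2}. Suppose that some $M$ has at least two non-trivial tensor factors. After applying an automorphism of $\mbC$, we can assume that a non-trivial factor $M_\tau$ of the smallest dimension belongs to an active $\tau$. Then $M=M_\tau\otimes M'$ with $\dim M'\ge\dim M_\tau$. Moreover, $\mbE_b\cap M=E_b\otimes M'$, where $E_b\subset M_\tau$ is a non-zero subspace depending holomorphically on $b$. Choose $0\ne w\in E_b$ and put $U:=w\otimes M'$. The locus $\Lambda(b,U)$ is given by the condition $w\in E_{b'}$. This amounts to $\dim(M_\tau/E_b)<\dim U$ equations, as required.

{\it Step 3}. We can now assume that exactly one ideal acts on each $M$, and that this ideal is active. Then $J$ has both eigenvalues $0$ and $1$ on $M$, so the scalar $J'|_M$ depends only on the isomorphism class of $M$. Hence $\End_H(V)$ commutes with $J$, and every rational $H$-submodule of~$V$ is a subvariation. We replace $V$ by an irreducible one, and $H$ by its image. This gives assumption~(1). The involution of $A$ is the Rosati involution, which is positive. We have
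$$
V_\mbC=\bigoplus_{\sigma\colon K\to\mbC}M_\sigma\otimes\mbC^m,
$$
where the modules $M_\sigma$ are irreducible, pairwise non-isomorphic, conjugate under $\operatorname{Aut}(\mbC)$, and of dimension $n:=mr$. In particular, $H$ is almost simple over $\mbQ$. The polarization identifies $M_{\overline\sigma}$ with $M_\sigma^*$.

{\it Step 4}. Let $p_\sigma,q_\sigma\ge 1$ be the dimensions of $M_\sigma^{1,0}$ and $M_\sigma^{0,1}$. Suppose that $q_\sigma<m$ for some $\sigma$. Then we take $U:=w\otimes\mbC^m$ with $0\ne w\in M_\sigma^{1,0}$, and $\Lambda(b,U)$ is given by $q_\sigma<\dim U$ equations. Since $p_\sigma=q_{\overline\sigma}$, we can assume that $p_\sigma,q_\sigma\ge m$ for all $\sigma$. In type IV these numbers are the signatures $p_i,q_i$.

{\it Step 5}. If $\dim D<g$, then \eqref{eq:rank bound} holds. So assume that $\dim D\ge g$. Let $2g_\tau$ be the dimension of the sum of those summands of $V_\mbC$ on which $\fh_\tau$ acts. Then $\dim D_\tau\ge g_\tau$ for some~$\tau$. Let $M$ be one of the corresponding summands. Their sum is a symplectic subspace, so $g_\tau\ge n/2$, and even $g_\tau\ge n$ if $M$ has no invariant symplectic form. By Satake's classification (\cite{Sat65}, \cite[1.3.9]{Del79}), the real form of $\fh_\tau$ and the module $M$ belong to the following list:
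\begin{itemize}
\item[a)] $\mathfrak{su}(p,q)$ with $p+q=n\ge 3$, or $\mathfrak{sp}(n,\mbR)$ with $n\ge 2$, or $\mathfrak{so}^*(n)$ with $n\ge 10$, and $M$ is the standard module or its dual;
\item[b)] $\mathfrak{su}(l,1)$ with $l\ge 3$, and $M=\Lambda^k\mbC^{l+1}$, $2\le k\le l-1$;
\item[c)] $\mathfrak{so}(l,2)$ with $l\ge 5$, and $M$ is a spin or half-spin module.
\end{itemize}
In cases b) and c) we have $\dim D_\tau=l$, and we claim that $g_\tau>l$. In case b) with $l=3$ the module is orthogonal, so $g_\tau\ge 6$. For $l\ge 4$ we have $g_\tau\ge l(l+1)/4>l$. In case c) we have $n=2^{\lfloor(l+1)/2\rfloor}$. For $5\le l\le 8$ the module is not symplectic, so $g_\tau\ge n>l$. For $l\ge 9$ we have $g_\tau\ge n/2>l$.

Thus, we are in case a). By conjugation, the image of $\fh_\mbC$ in every $\mathfrak{gl}(M_\sigma)$ is the same classical algebra $\mathfrak{sl}_n$, $\mathfrak{sp}_n$ or $\mathfrak{so}_n$. Its only irreducible modules of dimension $n$ are the standard one and its dual. So different pairs $\{\sigma,\overline\sigma\}$ correspond to different ideals $\fh_\tau$. Let $\fu$ be the centralizer of $A$ in $\mathfrak{sp}(V)$. The algebra $[\fu,\fu]_\mbC$ has one summand for each pair $\{\sigma,\overline\sigma\}$. This summand is $\mathfrak{sl}(M_\sigma)$ if $\sigma\ne\overline\sigma$, and is the algebra of the invariant bilinear form on $M_\sigma$ otherwise. Hence $\fh=[\fu,\fu]$, which gives assumption~(2).

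Finally, the inequality $\dim D\ge g$ and the table give $r\ge 3$ in type II. They give $r\ge 4$ in type~IV, because $p_iq_i\le m^2r^2/4$. In type III we have $2r=n\ge 10$. Together with Step 4, this gives assumption~(3).
\end{proof}

For the rest of the section we make the assumptions of Lemma~\ref{lemma:reduction}.

\subsection{Transversality}\label{subsection:transversality}

The group $G$ commutes with $A$, so $G^\der=H$. Hence $\Gamma\backslash D$ is a connected Shimura variety with generic Mumford--Tate group $G$. Denote by $q\colon D\to\Gamma\backslash D$ the quotient map. An {\it algebraic subvariety} of $D$ is an irreducible analytic component of the intersection of $D$ with a closed subvariety of its compact dual. We use the following case of the Ax--Schanuel theorem.

\begin{theorem}[{\cite[Theorem 1.1]{MPT19}}]\label{theorem:Ax-Schanuel}
Let $Y\subset D$ and $Z\subset\Gamma\backslash D$ be irreducible algebraic subvarieties. If a component of $Y\cap q^{-1}(Z)$ has dimension greater than $\dim Z-\codim Y$, then its image lies in a proper weakly special subvariety of $\Gamma\backslash D$.
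\end{theorem}

Here a weakly special subvariety is the image of a fiber $D_1\times\{x_2\}$ of the domain $D_1\times D_2$ of a Shimura subdatum, taken with respect to a decomposition of its adjoint group over $\mbQ$.

\begin{lemma}[cf. \cite{GMST24}]\label{lemma:transversality}
Let $b\in\tB$ lie over a very general point, and let $Y\subset D$ be an algebraic subvariety of codimension $c$ that contains $\varphi(b)$. Then $\varphi^{-1}(Y)$ has codimension at least $\min(\rho,c)$ at $b$.
\end{lemma}
\begin{proof}
Let $Z$ be the image of $B$ in $\Gamma\backslash D$. It is a projective variety of dimension $\rho$. The Mumford--Tate group at $b$ is $G$, so $q(\varphi(b))$ does not lie in a proper special subvariety. The adjoint group of~$G$ is simple over $\mbQ$. Hence the only proper weakly special subvariety through $q(\varphi(b))$ is the point itself. By Theorem~\ref{theorem:Ax-Schanuel}, the set $Y\cap q^{-1}(Z)$ has dimension at most $\max(0,\rho-c)$ at $\varphi(b)$. This proves the claim, because near $b$ the map $\varphi$ is a submersion onto a $\rho$-dimensional submanifold of $q^{-1}(Z)$.
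\end{proof}

\subsection{Type I}\label{subsection:type I}

Here $D$ is a product of $e$ Siegel spaces of genus $g/e$, and $\mbE_b$ is the sum of $e$ eigenspaces for $F$. Let $b$ be very general, and choose $\omega\in\mbE_b$ with a non-zero component in each eigenspace. The Hodge structures in $D$ for which $\omega$ has type $(1,0)$ form a product $Y$ of $e$ Siegel spaces of genus $g/e-1$. This is an algebraic subvariety of codimension $g$, and the germ of $\varphi^{-1}(Y)$ at $b$ is $\Lambda(b,\mbC\omega)$. By Lemmas~\ref{lemma:transversality} and~\ref{lemma:lambda},
$$
\min(\rho,g)\le\codim\Lambda(b,\mbC\omega)\le g-1.
$$
This proves \eqref{eq:rank bound} in type I.

\subsection{Types II, III and IV}\label{subsection:other types}

In these types the conclusion of Lemma~\ref{lemma:lambda} already holds on $D$, so it tells us nothing about $B$. We use instead the translation argument of \cite{GMST24}, which would also give a second proof in type I. It requires an arithmetic preparation.

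\begin{lemma}\label{lemma:isotropic}
The module $V$ contains an isotropic $A$-submodule of dimension one.
\end{lemma}
\begin{proof}
Such submodules are the $F$-points of a projective homogeneous variety. In types II and~III it is a form of the variety of isotropic planes in a symplectic or quadratic space of dimension $2r$. In type IV it is a form of the variety of flags of type $(m,mr-m)$ in a space of dimension $mr$. Projective homogeneous varieties of connected semisimple groups over number fields satisfy the Hasse principle \cite[Satz 4.3.3]{Har68}. So we only have to find a point at each place $v$ of $F$. We use the local classification of hermitian forms \cite[Chapter 10]{Sch85}.

In type II, if $A$ splits at $v$, as it does at all real places, we need an isotropic plane in a symplectic space of dimension $2r\ge 6$, which exists. Otherwise we have a hermitian form over a $p$-adic quaternion division algebra with its canonical involution. Such a form is isotropic in rank at least $2$.

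In type III, if $A$ splits at $v$, then $v$ is finite and we have a quadratic space of dimension $2r$. Its Witt index is at least $r-2\ge 3$. Otherwise we have a skew-hermitian form over a real or $p$-adic quaternion division algebra. Such a form is isotropic in rank at least $4$.

In type IV, if $v$ splits in $K$, the centralizer becomes a general linear group of size $r\ge 2$ over a central simple algebra of degree $m$, and the flag exists. If $v$ does not split, then $A$ becomes a matrix algebra, and we need a hermitian space of dimension $mr$ to have Witt index at least~$m$. For finite $v$ the index is at least $(mr-2)/2\ge m$, since $r\ge 4$. For real $v$ it is $\min(p_i,q_i)\ge m$.
\end{proof}

Complete this submodule $\ell$ to a hyperbolic plane $W_0=\ell\oplus\ell'$, where $\ell'$ is another isotropic $A$-submodule. Let $W_1:=W_0^\perp$ and $D_i:=D(W_i)$. Then $D_0\times D_1$ is the submanifold of $D$ where $W_0$ is a Hodge substructure. Fix a point $(x_0,x_1)$ in it. The set $Y:=\{x_0\}\times D_1$ consists of the Hodge structures in $D$ whose $(1,0)$-part contains that of $x_0$, so it is an algebraic subvariety. Passing from $V$ to $W_1$ lowers $r$ by $2$, and lowers $p_i$ and $q_i$ by $m$. From the table we get
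$$
c:=\codim Y=
\begin{cases}
e(2r-1),&\text{in type II};\\
e(2r-3),&\text{in type III};\\
em^2(r-1),&\text{in type IV}.
\end{cases}
$$
In all cases $c\le g$. Therefore, the next lemma gives \eqref{eq:rank bound} and completes the proof of Proposition~\ref{proposition:small codimension}.

\begin{lemma}
We have $\rho\le c-1$.
\end{lemma}
\begin{proof}
Suppose that $\rho\ge c$. We derive a contradiction in two steps.

{\it Step 1}. We show that, for a suitable choice of $W_0$, the projection of $\varphi(\tB)\cap(D_0\times D_1)$ to $D_0$ contains a non-empty open set. Take $b\in\tB$ over a very general point, and $a_0\in H(\mbR)^+$ with $a_0(x_0,x_1)=\varphi(b)$. By Lemma~\ref{lemma:transversality}, the set $\varphi^{-1}(a_0Y)$ has codimension at least $c$ at $b$. So there is a small closed $c$-dimensional complex ball $T\subset\tB$ that meets this set only at its center $b$.

Choose a holomorphic submersion $\kappa$ from a neighborhood of $(x_0,x_1)$ in $D$ to $\mbC^c$, such that $\kappa^{-1}(0)=Y$ and every nearby set $\{x\}\times D_1$ is a fiber. The map $\kappa\circ a_0^{-1}\circ\varphi\colon T\to\mbC^c$ vanishes only at $b$. By Rouch\'e's theorem in several variables, the image of $\kappa\circ a^{-1}\circ\varphi|_T$ contains a neighborhood of zero for all $a$ close to $a_0$. Since $H(\mbQ)$ is dense in $H(\mbR)$, we can take $a$ rational. Replacing $W_0$ by $aW_0$, we get the claim.

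{\it Step 2}. Fix a monodromy-invariant lattice $V_\mbZ$. Let $P$ be a positive multiple of the orthogonal projector onto $W_0$ that preserves $V_\mbZ$. Consider the set $\cX$ of pairs $(b,P')$, where $b\in B$ and $P'$ is a parallel transport of $P$ that is a Hodge endomorphism at $b$. It is a closed analytic subset of a covering space of $B$. The square of the Hodge norm of $P'$ is the constant $\operatorname{tr}(P^2)$. As $B$ is compact and $P'$ is integral, $\cX$ is compact.

The image of $P'$, with its lattice and polarization, defines a holomorphic map from $\cX$ to the Siegel modular variety $\cA$ of the lattice $W_0\cap V_\mbZ$. By Remmert's theorem, the image of this map is a compact analytic subset of $\cA$. Its preimage in the connected manifold $D_0$ is a closed analytic subset. By Step 1 it contains an open set, so it is the whole of $D_0$. Thus, $D_0$ has relatively compact image in $\cA$, and the Hodge norms of non-zero vectors of $W_0\cap V_\mbZ$ are bounded away from zero on $D_0$.

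On the other hand, for $t>0$ the operator equal to $t$ on $\ell$ and to $t^{-1}$ on $\ell'$ commutes with $A$ and preserves the polarization. So it acts on $D_0$. Along an orbit of this action, the Hodge norm of a vector of $\ell$ takes arbitrarily small values. This is a contradiction.
\end{proof}


\section{Complete subvarieties of the moduli space}\label{section:main}

In this section we combine Propositions~\ref{proposition:quotient} and~\ref{proposition:small codimension}. We first treat the subvarieties that contain a smooth curve, and then pass to the boundary strata.

\subsection{Subvarieties that contain a smooth curve}

Recall that $2f$ is the rank of the fixed part of $R^1\pi_*\mbQ$.

\begin{theorem}\label{theorem:interior}
For any complete family $\cC\to B$ of genus $g\ge 2$ with $\dim B>0$, we have
$$
\dim B\le g-f-1.
$$
In particular, a complete irreducible subvariety of $\cM_g^\ct$ that meets $\cM_g$ has dimension at most $g-1$.
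\end{theorem}
\begin{proof}
We use induction on $d:=\dim B$. Apply Section~\ref{subsection:quotients} to the open subset $B^\circ\subset B$ where the fibers are smooth. The identity is one of the maps $\phi_j$, so the map $B^*\to\cM_g$ has constant rank~$d$ and is quasi-finite.

By the Torelli theorem, the summand $\mbV'$ in $\mbV=\mbV^H\oplus\mbV'$ is non-zero. Proposition~\ref{proposition:small codimension} gives a point $b\in B^*$ and a subspace $U'$ of the Hodge bundle of $\mbV'$ at $b$, such that $\dim U'\ge 2$ and $\codim\Lambda(b,U')\le\dim U'-1$. Let $U$ be the sum of $U'$ and the $(1,0)$-part of $V^H_\mbC$. The latter is locally constant, so $\Lambda(b,U)=\Lambda(b,U')$, while $\dim U=\dim U'+f$. By Proposition~\ref{proposition:quotient}, one of the families $\cC^{(j)}$ satisfies
\begin{gather}\label{eq:base bound}
h_j\ge f+2,\qquad\mu_j\le h_j-f-1.
\end{gather}

We have $\mu_j\ge 1$. Otherwise $\cC^{(j)}$ would be isotrivial, and $\pi_1(B^*)$ would act through a finite group on a subspace of $V$ of dimension $2h_j>2f$. This is impossible, because the image of $\pi_1(B^*)$ has finite index in $\pi_1(B)$.

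Let $\Phi$ be an irreducible component of a non-empty fiber of the map $B^*\to\cM_{h_j}$. Its dimension is $d-\mu_j<d$. We claim that
\begin{gather}\label{eq:fiber bound}
d-\mu_j\le g-h_j.
\end{gather}
This is clear if $\Phi$ is a point. Otherwise, choose a smooth projective variety $B_1$, birational to $\Phi$, such that the map to $B$ is a morphism. The pull-back of $\cC$ to $B_1$ is a complete family. Since $\cC^{(j)}$ is isotrivial over $\Phi$, its fixed part has rank at least $2h_j$. So \eqref{eq:fiber bound} follows from the induction hypothesis. Adding \eqref{eq:fiber bound} and the second inequality in \eqref{eq:base bound}, we obtain $d\le g-f-1$.
\end{proof}

\subsection{Arbitrary subvarieties}

The remaining argument, including the examples, is the one used for small genus in \cite{GMST24}.

\begin{theorem}\label{theorem:main}
For $g\ge 2$ and $n\ge 0$, the largest dimension of a complete subvariety of $\cM^\ct_{g,n}$ is
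$$
\left\lfloor\frac{3g}{2}\right\rfloor-2+n.
$$
\end{theorem}
\begin{proof}
The forgetful map $\cM^\ct_{g,n}\to\cM^\ct_g$ is proper, with fibers of dimension $n$. So we can assume that $n=0$.

Let $Z\subset\cM_g^\ct$ be complete and irreducible. The dual graph of its general curve is a tree. Denote by $g_v$ and $n_v$ the genus and the valence of a vertex $v$. The gluing map $\prod_v\cM^\ct_{g_v,n_v}\to\cM_g^\ct$ is finite. Hence $Z$ is the image of a complete irreducible subvariety $Z'$ of the product, which has the same dimension and meets $\prod_v\cM_{g_v,n_v}$. Let $d_v$ be the dimension of the projection of $Z'$ to the factor corresponding to $v$. Then
$$
d_v\le
\begin{cases}
n_v-3,&\text{if $g_v=0$};\\
n_v-1,&\text{if $g_v=1$};\\
n_v+g_v-1,&\text{if $g_v\ge 2$}.
\end{cases}
$$
The second line holds because the coarse space of $\cM^\ct_{1,1}$ is affine, and the third one follows from Theorem~\ref{theorem:interior}. We can rewrite these bounds as $d_v\le\frac32g_v+(n_v-2)-\epsilon(g_v)$, where
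$$
\epsilon(0)=1,\qquad\epsilon(1)=\frac12,\qquad\epsilon(h)=\frac h2-1\quad\text{for $h\ge 2$}.
$$
For a tree we have $\sum_v(n_v-2)=-2$ and $\sum_vg_v=g$. Therefore,
\begin{gather}\label{eq:defect}
\dim Z\le\frac{3g}{2}-2-\sum_v\epsilon(g_v)\le\frac{3g}{2}-2.
\end{gather}

Let us show that the bound is attained. The boundary of the Satake compactification of $\cA_h$ has codimension $h$. Hence a general linear section of dimension $h-1$ is a complete subvariety of $\cA_h$. For $h=2,3$ the Torelli map is proper and dominant, so we get a complete subvariety $Z_h\subset\cM_h^\ct$ of dimension $h-1$. Write $g=g_1+\ldots+g_k$, where $k=\lfloor g/2\rfloor$ and $g_i\in\{2,3\}$. Consider the chains of $k$ curves in which the $i$-th curve varies in the preimage of $Z_{g_i}$ under the forgetful map. They form a complete subvariety of dimension $\sum(g_i-1)+2(k-1)=g+k-2=\lfloor 3g/2\rfloor-2$.
\end{proof}


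\section{Applications}

In this section we list some consequences and indicate the limits of the method.

\subsection{The closed Torelli locus}

The closure in $\cA_g$ of the locus of Jacobians of smooth curves is the image of $\cM_g^\ct$.

\begin{corollary}\label{corollary:Torelli}
For every $g\ge 2$, a complete subvariety of the closed Torelli locus has dimension at most $g-1$. In particular, this locus contains no compact Shimura subvariety of dimension $g$ or more.
\end{corollary}
\begin{proof}
The Torelli map is proper, so an irreducible complete subvariety is the image of a complete irreducible $Z\subset\cM_g^\ct$. Take $Z'$ as in the proof of Theorem~\ref{theorem:main}. The Jacobian of a glued curve is the product of the Jacobians of the pieces. Along $Z'$, the factors with $g_v=1$ are constant. By Theorem~\ref{theorem:interior}, a factor with $g_v\ge 2$ has at most $g_v-1$ moduli. The sum of these numbers does not exceed $g-1$.
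\end{proof}

\subsection{Subvarieties of the largest dimension}

Inequality \eqref{eq:defect} also locates the extremal subvarieties.

\begin{corollary}
Let $Z\subset\cM_g^\ct$ be a complete irreducible subvariety of dimension $\lfloor 3g/2\rfloor-2$. If $g$ is even, then all the components of the general curve of $Z$ have genus $2$. If $g$ is odd, then one component has genus $1$ or $3$, and all the others have genus $2$.
\end{corollary}
\begin{proof}
By \eqref{eq:defect}, the sum $\sum_v\epsilon(g_v)$ is zero for even $g$ and is at most $\frac12$ for odd $g$. The function~$\epsilon$ vanishes only at $2$, equals $\frac12$ at $1$ and $3$, and is at least $1$ elsewhere.
\end{proof}

\begin{remark}
The bound $g-1$ in Theorem~\ref{theorem:interior} is attained for $g=2,3$. We do not know whether it is attained for $g\ge 4$. For complete subvarieties of $\cM_g$, the theorem improves Diaz's bound $g-2$ only when $f\ge 2$. Finally, the restriction to characteristic zero is necessary in Theorem~\ref{theorem:main}. For $g\ge 3$ the locus of curves of $p$-rank zero has dimension $2g-3>\lfloor 3g/2\rfloor-2$.
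\end{remark}


\begin{thebibliography}{ACGH85}

\bibitem[And92]{And92} Y. Andr\'e, {\it Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

\bibitem[AC81]{AC81} E. Arbarello, M. Cornalba, {\it Su una congettura di Petri}, Comment. Math. Helv. 56 (1981), 1--38.

\bibitem[ACGH85]{ACGH85} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, {\it Geometry of algebraic curves, Vol. I}, Springer, 1985.

\bibitem[BDGR18]{BDGR18} A. Buryak, B. Dubrovin, J. Gu\'er\'e, P. Rossi, {\it Tau-structure for the double ramification hierarchies}, Comm. Math. Phys. 363 (2018), 191--260.

\bibitem[CDF+26]{CDF26} S. Canning, L. Drakengren, J. Feusi, D. Holmes, A. Iribar L\'opez, D. Nesterov, D. Oprea, R.~Pandharipande, J. Schmitt, Z. Sun, {\it Torelli loci, product cycles, and the homomorphism conjecture for~$\cA_g$}, arXiv:2601.04353.

\bibitem[CLS26]{CLS26} S. Canning, H. Larson, J. Schmitt, {\it The Gorenstein property and Pixton's conjecture for compact type moduli}, arXiv:2607.02249.

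\bibitem[Del71]{Del71} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem[Del79]{Del79} P. Deligne, {\it Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2 (1979), 247--289.

\bibitem[DM91]{DM91} C. Deninger, J. Murre, {\it Motivic decomposition of abelian schemes and the Fourier transform}, J.~Reine Angew. Math. 422 (1991), 201--219.

\bibitem[Dia84]{Dia84} S. Diaz, {\it A bound on the dimensions of complete subvarieties of $\cM_g$}, Duke Math. J. 51 (1984), 405--408.

\bibitem[Dia87]{Dia87} S. Diaz, {\it Complete subvarieties of the moduli space of smooth curves}, Proc. Sympos. Pure Math. 46, Part 1 (1987), 77--81.

\bibitem[FvdG04]{FvdG04} C. Faber, G. van der Geer, {\it Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004), 117--137.

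\bibitem[vdG99]{vdG99} G. van der Geer, {\it Cycles on the moduli space of abelian varieties}, in: Moduli of curves and abelian varieties, Vieweg, 1999, 65--89.

\bibitem[GL85]{GL85} M. Green, R. Lazarsfeld, {\it A simple proof of Petri's theorem on canonical curves}, in: Geometry today, Progr. Math. 60, Birkh\"auser, 1985, 129--142.

\bibitem[GK09]{GK09} S. Grushevsky, I. Krichever, {\it The universal Whitham hierarchy and the geometry of the moduli space of pointed Riemann surfaces}, Surv. Differ. Geom. 14 (2009), 111--129.

\bibitem[GMST24]{GMST24} S. Grushevsky, G. Mondello, R. Salvati Manni, J. Tsimerman, {\it Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

\bibitem[Hai13]{Hai13} R. Hain, {\it Normal functions and the geometry of moduli spaces of curves}, in: Handbook of moduli, Vol. I, International Press, 2013, 527--578.

\bibitem[Har68]{Har68} G. Harder, {\it Bericht \"uber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen}, Jahresber. Deutsch. Math.-Verein. 70 (1967/68), 182--216.

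\bibitem[KS03]{KS03} S. Keel, L. Sadun, {\it Oort's conjecture for $A_g\otimes\mbC$}, J. Amer. Math. Soc. 16 (2003), 887--900.

\bibitem[Kot92]{Kot92} R. Kottwitz, {\it Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992), 373--444.

\bibitem[Kri12]{Kri12} I. Krichever, {\it Real normalized differentials and compact cycles in the moduli space of curves}, arXiv preprint, 2012.

\bibitem[MW13]{MW13} S. Marcus, J. Wise, {\it Stable maps to rational curves and the relative Jacobian}, arXiv:1310.5981.

\bibitem[MPT19]{MPT19} N. Mok, J. Pila, J. Tsimerman, {\it Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019), 945--978.

\bibitem[Moo98]{Moo98} B. Moonen, {\it Linearity properties of Shimura varieties, I}, J. Algebraic Geom. 7 (1998), 539--567.

\bibitem[Pir89]{Pir89} G. P. Pirola, {\it Curves on generic Kummer varieties}, Duke Math. J. 59 (1989), 701--708.

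\bibitem[PT20]{PT20} G. P. Pirola, S. Torelli, {\it Massey products and Fujita decompositions on fibrations of curves}, Collect. Math. 71 (2020), 39--61.

\bibitem[Sat65]{Sat65} I. Satake, {\it Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965), 425--461.

\bibitem[Sch85]{Sch85} W. Scharlau, {\it Quadratic and Hermitian forms}, Springer, 1985.

\bibitem[Shi63]{Shi63} G. Shimura, {\it On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. 78 (1963), 149--192.

\end{thebibliography}

\end{document}
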